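\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbf A}
\newcommand{\HH}{\mathbf H}
\newcommand{\s}{\mathscr S}
\newcommand{\cC}{\mathscr C}
\newcommand{\pr}[2]{\langle #1^\vee,#2\rangle}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\nf}{nf}

\begin{document}
\title{Luna's classification in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the classification of wonderful varieties to characteristic $p$. Spherical subgroups are classified for every odd $p$. Spherical subgroup schemes, and with them all spherical varieties and the wonderful ones among them, are classified for every $p\geq5$; exceptional families appear for $p=5$ and $p=7$. Both ranges are optimal for the invariants used.
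\end{abstract}

\maketitle

\section*{Introduction}

A normal variety acted on by a connected reductive group $G$ is \emph{spherical} if a Borel subgroup has an open orbit on it. Over $\mathbb C$ the classification of these varieties rests on Luna's conjecture \cite{Lu01}, which says that wonderful $G$-varieties correspond bijectively to spherical systems. Losev \cite{Lo09} proved injectivity, and Bravi and Pezzini \cite{BP} completed the proof of surjectivity. See \cite{CF} for a different approach.

The theory of embeddings holds in every characteristic \cite{Kn91}, so the problem in characteristic $p$ is to classify the homogeneous spaces. Knop \cite{Kn14a,Kn14b} defined their invariants, settled rank one, and proposed a provisional notion of $p$-spherical system, noting that more axioms would be needed. Other work concerns parabolic subgroup schemes \cite{We93,Ma}, horospherical ones \cite{MT}, symmetric varieties \cite{DS99} and reductive spherical subgroups \cite{KR15,KR26}.

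Here we give complete axioms and prove existence and uniqueness: for spherical subgroups when $p\neq2$ (Theorem~\ref{thm:groups}), and for spherical subgroup schemes and wonderful varieties when $p\geq5$ (Theorem~\ref{thm:schemes}). In each case the invariants stop separating objects in the next smaller characteristic (\S\ref{s:sharp}). We do not classify subgroups for $p=2$, or non-reduced subgroup schemes for $p=3$.

The guiding idea, modelled on Steinberg's tensor product theorem, is that a spherical variety in characteristic $p$ comes from an ordinary spherical system of $G^{\Z}$ through the map $g\mapsto(\mathrm{Fr}^ig)_i$. Our existence proof starts from the theorem of \cite{BP}. Our uniqueness proof is related to the tangent space computations of \cite{AB05,CF,ACF18}, and the commutator argument of \S\ref{s:cell} follows \cite{We93}. As a byproduct, all the homogeneous spaces classified are defined over $\mathbb F_p$.

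Section~\ref{s:class} contains the statements. In Section~\ref{s:eq} we replace a subgroup by the equations of its colors, put in a normal form. Sections~\ref{s:uniq} and~\ref{s:exist} prove uniqueness and existence for subgroups, Section~\ref{s:nonred} treats subgroup schemes, and Section~\ref{s:G2} treats $\mathsf G_2$ in characteristic $3$.

\section{The classification}\label{s:class}

\subsection{Notations}
The field $k$ is algebraically closed of characteristic $p>2$, and $\Lambda=\Z[1/p]$. Passing to a central cover, we assume that $(G,G)$ is simply connected. We fix $T\subset B=TU$, with simple roots $S$, character group $X(T)$, fundamental weights $\omega_\alpha$ and a Weyl-invariant scalar product. The root subgroups are $u_\beta(s)=\sum s^je_\beta^{(j)}$, and $x_\beta$ are the corresponding coordinates. For $J\subseteq S$ we have the standard parabolic subgroup $P_J=L_JP_J^u$. We put $n_{\alpha\beta}=-\pr\alpha\beta$. An \emph{$\alpha$-line} is a curve $s\mapsto u_{-\alpha}(s)g$. \emph{Subgroups} are reduced, whereas \emph{subgroup schemes} need not be.

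Except in Theorem~\ref{thm:groups} and Section~\ref{s:G2}, we assume that \emph{$G$ has no factor $\mathsf G_2$ if $p=3$}. Thus the structure constants of $\Lie G$ are prime to $p$.

\subsection{Invariants}
Let $H$ be a spherical subgroup, and let $\Xi$ be the $\Lambda$-span of the weights of $B$-eigenfunctions on $G/H$. The \emph{colors} are the $B$-stable prime divisors, and the order along a color $D$ is a linear form $c(D,-)\colon\Xi\to\Lambda$. A simple root $\alpha$ \emph{moves} $D$ if $P_\alpha D\neq D$, and $S^p$ is the set of those moving no color. The set $\Sigma$ of \emph{spherical roots} consists of the outer normals to the facets of the valuation cone, taken primitive in $\Xi\cap\Z S$. Finally, $\A$ is the set of colors moved by $S\cap\Sigma$.

We use the following results of Knop: see \cite[\S\S2, 5 and Proposition~6.5]{Kn14a} and \cite[\S\S2, 4, 7]{Kn14b}.
\begin{itemize}
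\item[(K1)] A root $\alpha\in S\smallsetminus S^p$ moves two colors if $\alpha\in\Sigma$, and one otherwise. A general $\alpha$-line meets the preimage in $G$ of such a color $D$ in one point (two if $2\alpha\in\Sigma$), with multiplicity a power $q_{D,\alpha}$ of $p$. The sum $\sum_Dq_{D,\alpha}c(D,-)$ equals $\alpha^\vee$ (or $\frac12\alpha^\vee$ if $2\alpha\in\Sigma$). If $\alpha\in\Sigma$ then $c(D,\alpha)=1/q_{D,\alpha}$.
\item[(K2)] Distinct simple roots $\alpha,\beta$, not both in $\Sigma$, move the same color $D$ if and only if $\alpha\perp\beta$ and some $a\alpha+b\beta$ with $a,b>0$ lies in $\Sigma$. Then $a:b=q_{D,\alpha}:q_{D,\beta}$.
\item[(K3)] If $D\in\A$, $\sigma\in\Sigma$ and $c(D,\sigma)>0$, then $\sigma$ is a simple root moving $D$.
\item[(K4)] We have $S^p\perp\Xi$, and each $\sigma\in\Sigma$ appears in Table~\ref{tab}. If $G$ is adjoint, a subgroup with $\Sigma=\{\sigma\}$ and $\Xi=\Lambda\sigma$ is determined up to conjugacy by $\sigma$ and $S^p$.
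\item[(K5)] Distinct spherical roots satisfy $(\sigma,\tau)\leq0$.
\end{itemize}

\begin{table}[ht]
\caption{Spherical roots}\label{tab}
\begin{tabular}{lll}
$\supp\sigma$ & $\sigma$ & $\supp\sigma\smallsetminus S^p$\\ \hline
$\mathsf A_1$ & $\alpha_1$ or $2\alpha_1$ & $\{\alpha_1\}$\\
$\mathsf A_1\times\mathsf A_1$ & $\alpha+p^\ell\beta$, $\ell\geq0$ & $\{\alpha,\beta\}$\\
$\mathsf A_n$, $n\geq2$ & $\alpha_1+\dots+\alpha_n$ & $\{\alpha_1,\alpha_n\}$\\
$\mathsf B_n$, $n\geq2$ & $\alpha_1+\dots+\alpha_n$ & $\{\alpha_1\}$ or $\{\alpha_1,\alpha_n\}$\\
$\mathsf B_n$, $n\geq2$ & $2\alpha_1+\dots+2\alpha_n$ & $\{\alpha_1\}$\\
$\mathsf B_3$ & $\alpha_1+2\alpha_2+3\alpha_3$ & $\{\alpha_3\}$\\
$\mathsf C_n$, $n\geq3$ & $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ & $\{\alpha_2\}$ or $\{\alpha_1,\alpha_2\}$\\
$\mathsf D_n$, $n\geq3$ & $2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$ & $\{\alpha_1\}$\\
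$\mathsf F_4$ & $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ & $\{\alpha_4\}$\\
$\mathsf G_2$ & $2\alpha_1+\alpha_2$ or $4\alpha_1+2\alpha_2$ & $\{\alpha_1\}$\\
$\mathsf G_2$ & $\alpha_1+\alpha_2$ & $\{\alpha_1,\alpha_2\}$
\end{tabular}
\end{table}

\subsection{Spherical subgroups}
The following axioms adapt those of Luna and Knop. The essential addition is (A3).

\begin{definition}
A \emph{$p$-spherical datum} $\s=(S^p,\Sigma,\A,\Xi)$ consists of a set $S^p\subseteq S$, a $\Lambda$-module $\Xi\subseteq X(T)\otimes\Lambda$, a set $\Sigma$ of primitive elements of $\Xi\cap\Z S$, and a finite set $\A$ with linear forms $c(D,-)\colon\Xi\to\Lambda$, subject to these conditions.
\begin{itemize}
\item[(S)] $S^p\perp\Xi$, each $\sigma\in\Sigma$ is as in Table~\ref{tab}, and $(\sigma,\tau)\leq0$ for $\sigma\neq\tau$ in $\Sigma$.
\item[(A1)] The maximum of $c(D,-)$ on $\Sigma$ is $1$. If $c(D,\sigma)>0$, then $\sigma\in S$ and $c(D,\sigma)=p^{-\ell(D,\sigma)}$ for an integer $\ell(D,\sigma)$; we say that $\sigma$ moves $D$.
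\item[(A2)] Each $\alpha\in S\cap\Sigma$ moves exactly two elements $D,D'$, and the forms $c^D_\alpha=c(D,-)/c(D,\alpha)$ satisfy $c_\alpha^D+c_\alpha^{D'}=\alpha^\vee$.
\item[(A3)] In this situation, $c_\alpha^D(\sigma)\in\Z$ for every $\sigma\in\Sigma$ moving neither $D$ nor $D'$.
\item[($\Sigma1$)] If $2\alpha\in\Sigma$ with $\alpha\in S$, then $\pr\alpha\Xi\subseteq2\Lambda$.
\item[($\Sigma2$)] If $\alpha+p^\ell\beta\in\Sigma$ with $\alpha\perp\beta$ in $S$, then $\beta^\vee=p^\ell\alpha^\vee$ on $\Xi$.
\end{itemize}
\end{definition}

By (S), the set $\Sigma$ is linearly independent. A spherical root as in ($\Sigma2$) is called \emph{split}, and $\alpha,\beta$ are called \emph{partners}. By (S) and ($\Sigma2$), a root has at most one partner. The set $\Delta$ of \emph{colors} of $\s$, with their weights $\omega_D$, consists of:
\begin{itemize}
\item the $D\in\A$, with $\omega_D=\sum p^{\ell(D,\alpha)}\omega_\alpha$, summed over the roots moving $D$;
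\item for $2\alpha\in\Sigma$, a color with $\omega_D=2\omega_\alpha$ and $c(D,-)=\frac12\alpha^\vee$;
\item for each split root $\alpha+p^\ell\beta$, a color with $\omega_D=\omega_\alpha+p^\ell\omega_\beta$ and $c(D,-)=\alpha^\vee$;
\item for every other $\alpha\in S\smallsetminus(S^p\cup\Sigma)$, a color with $\omega_D=\omega_\alpha$ and $c(D,-)=\alpha^\vee$.
\end{itemize}
In all cases $\alpha$ moves $D$ if $\pr\alpha{\omega_D}\neq0$, and $\ell(D,\alpha)$ is the $p$-adic valuation of this coefficient. We call $\s$ \emph{untwisted} if all $\ell(D,\alpha)$ vanish.

\begin{theorem}\label{thm:groups}
Let $p$ be odd. A spherical subgroup is determined up to conjugacy by $(S^p,\Sigma,\A,\Xi)$. If $p\geq5$, or if $G$ has no factor $\mathsf G_2$, the quadruples that occur are exactly the $p$-spherical data.

For $p=3$ in general, they are obtained by applying special isogenies of factors $\mathsf G_2$ to the $p$-spherical data that satisfy the following condition.
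\begin{itemize}
\item[(G)] If the short simple root of a factor $\mathsf G_2$ is in $S^p$, so is the long one. There are no two factors $\mathsf G_2$ such that the short simple root of each is the partner of the long simple root of the other.
\end{itemize}
\end{theorem}

\subsection{Unfolding}

\begin{lemma}\label{l:partner}
Let $a\alpha+b\beta\in\Sigma$ be split, and let $\tau$ be another spherical root, not orthogonal to $\alpha$.
\begin{enumerate}
\item If $\tau$ is not split, then $a=b$.
\item If $\tau=a'\alpha'+b'\beta'$ is split then, after relabelling, the only edges among the four roots are $\alpha\alpha'$ and $\beta\beta'$. Moreover $n_{\alpha\alpha'}=n_{\beta\beta'}$ and $a:b=a':b'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\pr\alpha\tau/a=\pr\beta\tau/b\neq0$. In (1), $\tau$ therefore lies in a component of rank $\geq3$. There, by Table~\ref{tab}, its pairings with simple coroots have absolute value $\leq4$. The value $3$ occurs only for $\alpha_1+2\alpha_2+3\alpha_3$ in $\mathsf F_4$, which pairs non-trivially with two adjacent roots only. So both pairings are prime to $p$, and $a=b$.

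In (2) each of the four roots lies on an edge, so the edges form a matching or a path. Modulo $2$, axiom ($\Sigma2$) gives $n_{\alpha\alpha'}+n_{\alpha\beta'}\equiv n_{\beta\alpha'}+n_{\beta\beta'}$, and the same with transposed indices. For a path this would need two double edges. For a matching, $a'n_{\alpha\alpha'}/a=b'n_{\beta\beta'}/b$ gives the claim.
\end{proof}

\begin{lemma}\label{l:share}
Let $\eta\in S\cap\Sigma$ share one color $D$ with $\beta$ and its other color $D'$ with $\theta$. If $\eta$ is adjacent to $\theta$, then $\ell(D,\eta)=\ell(D,\beta)$, $\ell(D',\eta)=\ell(D',\theta)$, $n_{\eta\theta}=1$ and $n_{\beta\theta}=2$.
\end{lemma}
\begin{proof}
By (A2), two roots never share both colors, so $\beta\neq\theta$. Put $a=c_\eta^{D'}(\theta)$ and $b=c^D_\eta(\beta)$, both in $p^\Z$. Then
\begin{equation}\label{e:recip}
-c_\beta^D(\theta)=(n_{\eta\theta}+a)/b,\qquad -c_\theta^{D'}(\beta)=(n_{\eta\beta}+b)/a .
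\end{equation}
Suppose that $\beta$ and $\theta$ share a color. Then the first number lies in $n_{\beta\theta}+p^\Z$. So $n_{xz}\equiv n_{yz}\pmod2$ for every labelling $x,y,z$ of the three roots. Starting from an edge with $n_{xy}=1$, we find that $z$ is adjacent to $y$, hence $x\perp z$, hence $n_{yx}=n_{yz}=2$. This is impossible.

So by (A3) the numbers \eqref{e:recip} are positive integers, at most $n_{\beta\theta}$ and $n_{\theta\beta}$. Hence $\beta$ is adjacent to $\theta$ and $n_{\eta\beta}=0$. The second number gives $a=b$, and then the first gives $a=n_{\eta\theta}=1$ and $n_{\beta\theta}=2$.
\end{proof}

Consider the Dynkin diagram $S\times\Z$ of $G^\Z$. Write $\alpha[i]$ for the $i$-th copy of $\alpha$, and put $\iota^*\alpha[i]=p^i\alpha$. For $\sigma\in\Sigma$ let $\sigma[i]$ be its $i$-th copy, except that $(\alpha+p^\ell\beta)[i]=\alpha[i]+\beta[i+\ell]$ for a split root. For $D\in\Delta$ introduce colors $D[i]$, moved by the roots $\alpha[i+\ell(D,\alpha)]$. If $D\notin\A$, then $c(D[i],-)$ is given by a coroot as above. If $\alpha\in S\cap\Sigma$ moves $D$ and $D'$, put
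\[
C_\alpha^D(\sigma)=\begin{cases}
x^{\ell(D,\alpha)-\ell(D,\sigma)}&\text{if $\sigma$ moves $D$,}\\
\pr\alpha\sigma-C_\alpha^{D'}(\sigma)&\text{if $\sigma$ moves only $D'$,}\\
c_\alpha^D(\sigma)&\text{otherwise,}
\end{cases}
\]
and let $c(D[i],\sigma[j])$ be the coefficient of $x^{i-j}$ in $x^{-\ell(D,\alpha)}C_\alpha^D(\sigma)\in\Z[x^{\pm1}]$.

\begin{proposition}\label{p:unfold}
This pairing does not depend on $\alpha$, and the \emph{unfolding} $\widetilde\s$ so defined satisfies Luna's axioms for a spherical system. For $\mu$ in the span of $\widetilde\Sigma=\{\sigma[j]\}$ we have
\begin{equation}\label{e:digits}
c(D,\iota^*\mu)=\textstyle\sum_ip^ic(D[i],\mu).
\end{equation}
\end{proposition}
\begin{proof}
Independence of $\alpha$ is clear if $\sigma$ moves $D$. Otherwise, let $D$ be moved by several roots. By Lemma~\ref{l:share}, Table~\ref{tab} and ($\Sigma1$), we have $C_\alpha^D(\sigma)=-mx^j$ with $0\leq m\leq3$. If $m<p$, such a monomial is determined by its value at $x=p$, and we are done.

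If $m=p=3$, then $\pr\alpha\sigma=-3$. So either $\sigma=\alpha_1+2\alpha_2+3\alpha_3$ in $\mathsf F_4$, or $\sigma$ is split with both partners adjacent to $\alpha$. In both cases every other root of $S\cap\Sigma$ is orthogonal to $\sigma$. This forces $c(D,\sigma)=0$, a contradiction.

The axioms on $\A$ and \eqref{e:digits} hold by construction. The other axioms, including pairwise non-acuteness, follow from Lemma~\ref{l:partner}.
\end{proof}

For a finite interval $I\subset\Z$, called a \emph{window}, we keep the spherical roots $\Sigma_I$ supported in $S\times I$ and the colors moved by $S\times I$. This gives an untwisted datum $\s_I$ for $G^I$, with $\Xi=\Lambda\Sigma_I$.

\subsection{Subgroup schemes and wonderful varieties}
Let $\HH$ be a spherical subgroup scheme, and $\s$ the datum of $H=\HH_{\rm red}$. Let $M$ be the weight lattice of $G/\HH$. Let $p^{e_D}$ be the multiplicity of $D$ in the pull-back to $G/H$ of the corresponding color of $G/\HH$.

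Given any $\s$ and any $e\in\N^\Delta$, call $D[i]$ \emph{upper} if $i\geq e_D$, and \emph{lower} otherwise. A simple root in $\widetilde\Sigma$ is \emph{mixed} if it moves one upper and one lower color. Two adjacent mixed roots with the same upper color form an \emph{exceptional pair}.

\begin{definition}
A triple $(\s,e,M)$, where $M\subseteq X(T)$ is a subgroup with $\Lambda M=\Xi$, is \emph{admissible} if the following hold.
\begin{itemize}
\item[(M1)] $c(D,M)\subseteq p^{e_D}\Z$ for all $D\in\Delta$.
\item[(M2)] $\iota^*(\theta'+(1+n_{\theta\theta'})\theta)\in M$ for each exceptional pair $\theta,\theta'$, in either order.
\item[(M3)] Let $\mu\in\N\widetilde\Sigma$ involve no member of an exceptional pair. If all lower colors are $\leq0$ on $\mu$, then they vanish on $\mu$, and $\iota^*\mu\in M$.
\end{itemize}
\end{definition}

In an admissible triple, an exceptional pair is a double edge with $p=5$ or a triple edge with $p=7$ (Lemma~\ref{l:exc}). Both occur. Take $G$ of type $\mathsf B_2$ or $\mathsf G_2$ and $\s$ untwisted, with $\Sigma=S$ and one shared color. Let $e_D$ be $0$ for that color and $1$ for the other two, and let $M$ be spanned by the two elements in (M2).

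Recall that a smooth complete $G$-variety is \emph{wonderful} if its orbit closures are exactly the intersections of a family of smooth prime divisors which cross transversally and have a common point. We also require it to be spherical, which is automatic over $\mathbb C$.

\begin{theorem}\label{thm:schemes}
Let $p\geq5$. The map $\HH\mapsto(\s,e,M)$ is a bijection from conjugacy classes of spherical subgroup schemes onto admissible triples. Wonderful $G$-varieties correspond bijectively to the admissible triples in which $M$ has a basis of positive multiples of the elements of $\Sigma$.
\end{theorem}

\subsection{Sharpness}\label{s:sharp}
Let $p=2$ and $G=\mathrm{SL}_2\times\mathrm{SL}_2$. The normalizer of $T$, and its subgroup generated by $T$ and the longest Weyl element, have the same $\Xi$, the same spherical roots and the same two colors.

Let $p=3$ and $G=\mathrm{SL}_3$. The simple roots agree on $\Lie T$, so $\Lie B^-+k(e_{\alpha_1}+e_{\alpha_2})$ is a restricted subalgebra normalized by $U^-$. Let $K$ be the corresponding subgroup scheme of the Frobenius kernel $G_1$. Then $U^-K$ and $U^-G_1$ are not conjugate, but both have reduced part $U^-$, $e_D=1$ and $M=3X(T)$.

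\section{Equations of colors}\label{s:eq}

\subsection{Normal forms}
Let $V(\omega)=\{F\in k[G]\mid F(b^{-1}g)=\omega(b)F(g)\}$, on which $G$ acts by right translation. Write $F=\sum_{\mu\in\N S}F_\mu$, where $F_\mu$ has weight $\mu-\omega$. Then $F_0=F(1)v_\omega$, where $v_\omega$ spans the $U^-$-fixed vectors. The $\mu\neq0$ with $F_\mu\neq0$ are the \emph{exponents} of $F$. Restriction to $L_J$ kills exactly the components with $\mu\notin\N J$.

Fix dominant weights $(\omega_D)_{D\in\Delta}$, each with a coefficient prime to $p$. Put $v=(v_D)=(v_{\omega_D})$, and let $P=P_{S^p}$, where $S^p$ is the set of roots moving no $D$.

\begin{definition}
A \emph{tuple} is a family $f_D\in V(\omega_D)$ with $f_D(1)=1$ and the following property. If $J\subseteq S$ moves $D$ and $q=\min_{\alpha\in J}p^{\ell(D,\alpha)}$, then each $(gf_D)|_{L_J}$ is a $q$-th power, up to a character.
\end{definition}

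The $q$-th roots of the $f_D|_{L_J}$ form a tuple $f^J$ for $L_J$. For $g$ in $\Omega=\{\prod f_D\neq0\}$ we have the tuple $g*f=(gf_D/f_D(g))_D$. In particular $t*f=\sum\mu(t)f_\mu$ for $t\in T$.

\begin{lemma}\label{l:tuple}
If $BH$ is open, the reduced equations of the preimages in $G$ of the colors form a tuple.
\end{lemma}
\begin{proof}
Suppose that all coefficients of $\omega$ are divisible by $p$, and that $F\in V(\omega)$ is a $p$-th power on all $\alpha$-lines. Under left translation, $F$ is killed by $\Lie(B\cap(G,G))$ and by the $e_{-\alpha}$. These generate $\Lie(G,G)$, so $F$ is a $p$-th power up to a character. By (K1) this applies repeatedly to $(gf_D)|_{L_J}$. For $J=S$ it shows that some $q_{D,\alpha}$ equals $1$.
\end{proof}

For each root $\beta$ of $P^u$ choose $D(\beta)$ moved by $\supp\beta$, and $\alpha\in\supp\beta$ moving it with $\ell(D(\beta),\alpha)$ minimal. Choose also a chain of roots $\alpha=\beta_1,\dots,\beta_h=\beta$ with simple differences. Let $F$ be the $D(\beta)$-component of $f^{\supp\beta}$, and put
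\[
z_\beta(f)=\kappa^{-1}\bigl(e_{-\beta_1}e_{\beta_1-\beta_2}\cdots e_{\beta_{h-1}-\beta_h}F\bigr)(1).
\]
Here $\kappa$ is the value of the same functional on $e_\beta v$. It is prime to $p$, being a product of structure constants and of the $\alpha$-coefficient of the weight of $F$. The same computation shows that
\begin{equation}\label{e:nonzero}
e_\beta v_D\neq0\quad\text{if $\omega_D$ has a coefficient prime to $p$ on $\supp\beta$.}
\end{equation}
Call $f$ \emph{normal} if all $z_\beta(f)$ vanish.

\begin{lemma}
Every tuple is uniquely of the form $u*\nf(f)$, with $u\in P^u$ and $\nf(f)$ normal. This decomposition commutes with $T$ and with $f\mapsto f^J$. It is given by polynomials in $p$-power roots of the coordinates of $f$. In the untwisted case no roots are needed, and the formulas are defined over $\Z_{(p)}$.
\end{lemma}
\begin{proof}
The function $z_\beta$ is homogeneous of weight $\beta$. Moreover, $z_\beta(u*f)$ equals $x_\beta(u)$ plus a polynomial in the coordinates of $F$ and the $x_\rho(u)$ with $\rho<\beta$. Now solve by induction on the height.
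\end{proof}

\subsection{Solutions}
Suppose we are also given $\Xi$ and forms $c(D,-)\colon\Xi\to\Lambda$, such that $\chi-\sum c(D,\chi)\omega_D$ is orthogonal to $S$ for all $\chi\in\Xi$. For a tuple $f$, let $\varphi_\chi\colon\Omega\to k^\times$ be $\prod f_D^{c(D,\chi)}$ multiplied by the element of $X(G)\otimes\Lambda$ which makes it a $B$-eigenfunction of weight $\chi$.

\begin{definition}
A \emph{solution} is a normal tuple, with exponents in $\Xi$, such that
\begin{equation}\label{e:E}
\nf(g*f)=\textstyle\sum_\mu\varphi_{-\mu}(g)f_\mu\qquad\text{for all }g\in\Omega .
\end{equation}
Its group is $H(f)=\{h\in\Omega\mid h*f=f,\ \varphi_\chi(h)=1\text{ for all }\chi\in\Xi\}$.
\end{definition}

If $f$ is a solution, so are $t*f$ and $f^J$ (with $c$ rescaled). So is the truncation of $f$ to a face of the cone spanned by its exponents, since it is a limit of tuples $t*f$. We write $f^\Theta$ for the truncation to the face spanned by a set $\Theta$ of spherical roots. We may also shrink $\Xi$, as long as it contains the exponents.

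\begin{proposition}\label{p:sol}
\begin{enumerate}
\item After conjugation, the equations of the colors of a spherical subgroup $H$ form a solution $f$, and $H=H(f)$.
\item For any solution $f$, the group $H(f)$ is spherical, with module $\Xi$ and with $BH(f)=\Omega$. Its spherical roots span the same cone as the exponents of $f$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Conjugate $H$ so that $BH$ is open and $f$ is normal. We have $P=B(P\cap H)$. So the image of $P\cap H$ in $P/P^u$ is transitive on the full flag variety, and therefore contains the derived group. Hence the $P^u$-orbits on $\Omega/H$ are the $U$-orbits, which are the fibers of $(\varphi_\chi)_\chi$. Thus $g\in P^utH$ for every $t\in T$ with $\chi(t)=\varphi_{-\chi}(g)$ on $\Xi$, and then $\nf(g*f)=t*f$. For $g=1$ this puts the exponents in $\Xi$, and in general it gives \eqref{e:E}. If $g\in H(f)$, then $g=uh$ with $u*f=f$, so $u=1$.

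(2) By \eqref{e:E} we have $\Omega=P^uTH(f)$. The $\varphi_\chi$ are $H(f)$-invariant, and $H(f)$ contains the kernel of $\Xi$ in $T$. So its module is $\Xi$.

An invariant valuation of $G/H(f)$ extends to a left-invariant valuation $\nu$ of $k(G)$ \cite[\S1]{Kn91}. As functions of $g$, the coordinates of $gf_D$ are combinations of left translates of $f_D$. So $\nu\geq0$ on the coordinates of $g*f$, and on those of $\nf(g*f)$. Hence $\nu(\varphi_\mu)\leq0$ for every exponent $\mu$.

Conversely, let $\lambda$ be a cocharacter which is $\geq0$ on the exponents. The order of $F(g\lambda(s))$ at $s=0$, for general $g$, is a left-invariant valuation $\nu_\lambda(F)$ with $\nu_\lambda(\varphi_\chi)=-\langle\lambda,\chi\rangle$. So $\lambda\geq0$ on the spherical roots.
\end{proof}

For $\alpha$ moving $D$, let $w_{\alpha,D}(g)$ be $z_\alpha(g*f)$ computed with $D(\alpha)=D$. It satisfies $w_{\alpha,D}(ug)=w_{\alpha,D}(g)+x_\alpha(u)$. On an $\alpha$-line it is a non-zero multiple of the logarithmic derivative of the $p^{\ell(D,\alpha)}$-th root of $f_D$. If $\alpha$ moves two colors $D,D'$ of $H$, then $U$-invariance gives
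\begin{equation}\label{e:wr}
w_{\alpha,D}-w_{\alpha,D'}=a\varphi_{-\alpha}\quad\text{with }a\neq0 .
\end{equation}

A \emph{realization} of a datum $\s$ is a solution for its $(\omega_D,\Xi,c)$ whose exponents span the cone $\Q_{\geq0}\Sigma$.

\begin{proposition}\label{p:real}
If $f$ is a realization of $\s$, then the $f_D$ are the equations of the colors of $H(f)$, and $H(f)$ has invariants $\s$.
\end{proposition}
\begin{proof}
By Proposition~\ref{p:sol} the invariants $S^p$, $\Xi$ and $\Sigma$ agree. Each $f_D$ is a product of equations of colors of $H(f)$, and every color occurs. Count zeros on a general $\alpha$-line, using (K1). If $\alpha$ moves $D$, we see that exactly one color $E_\alpha$ moved by $\alpha$ occurs in $f_D$, and that it occurs in no other $f_{D'}$. So $c(E_\alpha,-)$ is a positive multiple of $c(D,-)$. By (K2) and (K3), $E_\alpha$ does not depend on $\alpha$. Thus $f_D$ is a power of one equation, and its weight shows that this power is $1$.
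\end{proof}

\begin{lemma}\label{l:complete}
Let $H$ lie in a parabolic subgroup $Q$, and let $\mu\in\N\Sigma$. If $c(D,\mu)\leq0$ for all colors dominating $G/Q$, then $\mu=0$.
\end{lemma}
\begin{proof}
A complete toroidal embedding of $G/H$ maps to $G/Q$ \cite[\S4]{Kn91}. A power of $\varphi_{-\mu}$ is regular on the preimage of the open cell, hence algebraic over $k(G/Q)$. But $G/Q$ has rank $0$.
\end{proof}

\subsection{The axioms are necessary}

\begin{proposition}\label{p:axioms}
The invariants of a spherical subgroup form a $p$-spherical datum.
\end{proposition}
\begin{proof}
All axioms except (A3) follow from (K1)--(K5) and Lemma~\ref{l:tuple}. Let $\alpha$ move $D^\pm$, and suppose that $m^\pm=-c_\alpha^{D^\pm}(\sigma)$ are $\geq0$. It is enough to show that one of them is an integer, and we may assume $\pr\alpha\sigma<0$. If $\sigma$ is split, then it has equal coefficients by Lemma~\ref{l:partner}(1), whose proof did not use (A3).

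Truncate the solution to $\{\alpha,\sigma\}$, restrict it to $\{\alpha\}\cup\supp\sigma$, and intersect $\Xi$ with $\Q\alpha+\Q\sigma$. The $m^\pm$ do not change, since they are the orders of $\varphi_{-\sigma}$ at two points of a general $\alpha$-line. So we may assume that $H=H(f)$ has rank $2$ with $\Sigma=\{\alpha,\sigma\}$, and that $f$ is its tuple of colors. These colors are untwisted.

Let $T_0\subset H$ be the connected kernel of $\Xi$ in $T$, and let $T_1\supseteq T_0$ be a maximal torus of $H\cap P_\alpha$. Conjugating by an element of $P^u_\alpha$ that centralizes $T_0$, we get $T_1\subset L_\alpha$, although $f$ may no longer be normal. The torus $T_1$ acts non-trivially on $B\backslash P_\alpha=\mathbb P^1$ and fixes the two points given by $D^\pm$. Represent the first by $g\in L_\alpha$ with $T'=gT_1g^{-1}\subset T$. Then $T'$ kills $\sigma+m^+\alpha$, because the corresponding $\varphi_\chi$ is invertible at $g$. It does not kill $\alpha$.

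For $E\neq D^+$, the vector $gf_E$ is a $T'$-eigenvector with $f_E(g)\neq0$. So its exponents lie on the line through $\sigma+m^+\alpha$. Since $g$ changes exponents only by multiples of $\alpha$, we conclude:
\[
\text{if $f_E$ has an exponent in $r\sigma+\Q\alpha$, then $r(\sigma+m^+\alpha)\in\Z S$.}
\]

Suppose $\alpha\notin\supp\sigma$. The restriction of $f$ to $\supp\sigma$ differs from $v$, so some $f_E$ with $E\neq D^\pm$ has an exponent $r\sigma$. As $r\sigma-\omega_E$ is a weight of $V(\omega_E)$, we have $r\leq2(\omega_E,\sigma)/(\sigma,\sigma)$. By Table~\ref{tab} this bound is $\leq2$, and it is $1$ if $\sigma\in2\Z S$. So $r\in\{\frac12,1,2\}$ and $rm^+\in\Z$.

If $\alpha\in\supp\sigma$, then $\sigma=\alpha_1+\alpha_2$ in $\mathsf G_2$, and $p\geq5$. Some $f_E$ has an exponent outside $\Z\alpha$, and by symmetry we may assume $E\neq D^+$. Then $rm^+\in\Z$ with $r\in\{1,2,3,4\}$. In both cases $m^+\in\Lambda$ gives $m^+\in\Z$.
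\end{proof}

\section{Uniqueness}\label{s:uniq}

\subsection{Tangent vectors}
Let $|S|\geq2$ and $\supp\gamma=S$. A vector $\delta\in\bigoplus_DV(\omega_D)$ with the single exponent $\gamma$ is \emph{tangent} if it does not lie in $\sum_\rho ke_\rho v$, while all $e_{-\alpha}^{(j)}\delta$ with $\alpha\in S$ and $j\geq1$ do.

\begin{lemma}\label{l:tangent}
Let $\delta$ be tangent.
\begin{enumerate}
\item If some $e^{(j)}_{-\alpha}\delta\neq0$ and $\alpha$ does not move all colors, then $\gamma$ is a root.
\item Suppose that no simple root moves all colors. Then $\gamma$ is a root, and there are $\alpha\neq\alpha'$ in $S$ with the following properties: $\pr{\alpha'}\gamma>0$; $\gamma-\alpha$ is a root with support $S\smallsetminus\{\alpha\}$; and if $E$ is not moved by $\alpha'$, then the only coefficient of $\omega_E$ prime to $p$ is at $\alpha$. After subtracting a multiple of $e_\gamma v$ from $\delta$, we have $\delta_E=0$ for these $E$, and $e_{-\alpha}\delta\neq0$.
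\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $E$ not be moved by $\alpha$. By \eqref{e:nonzero} we have $e_{\gamma-j\alpha}v_E\neq0$, so $\delta_E\neq0$. Its $\alpha$-weight is $n=\pr\alpha\gamma$. The $\mathrm{SL}_2$-module it generates has the weight $-n$, so $e_{-\alpha}^{(i)}\delta\neq0$ for some $i\geq\max(n,1)$. Then $\gamma-i\alpha$ and its reflection $\gamma+(i-n)\alpha$ are roots, and hence so is $\gamma$.

(2) Since $\delta$ is not $U^-$-fixed, $\gamma$ is a root by (1). Root strings show that $e_{-\alpha}^{(j)}\delta=0$ for $j\geq p$, so only the operators $e_{-\alpha}$ matter. Choose $\alpha'$ with $\pr{\alpha'}\gamma>0$, and subtract a multiple of $e_\gamma v$ so that $e_{-\alpha'}\delta=0$. Now $\delta$ is fixed by $U_{-\alpha'}$, so its components of positive $\alpha'$-weight vanish. These include the $\delta_E$ in the statement. For some $\alpha$, the vector $e_{-\alpha}\delta$ is a non-zero multiple of $e_{\gamma-\alpha}v$. Hence $e_{\gamma-\alpha}v_E=0$ for all these $E$, and we apply \eqref{e:nonzero}.
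\end{proof}

\subsection{Comparison of two realizations}

\begin{lemma}\label{l:rk1}
If $f,f'$ are realizations of $\s$ and $\sigma\in\Sigma$, then the truncations $f^\sigma$ and $f'^\sigma$ are conjugate under $T$.
\end{lemma}
\begin{proof}
Restrict to $\supp\sigma$ and take $\Xi=\Lambda\sigma$. By (K4) the two groups are conjugate. If $\sigma\notin S$, a product of equations of their colors is determined by its weight. If $\sigma\in S$, the two members of either tuple are the two colors, which the normalizer exchanges. So $f'^\sigma=g*f^\sigma$ for some $g$, and \eqref{e:E} concludes.
\end{proof}

\begin{proposition}\label{p:uniq}
Two realizations of $\s$ with $f^\sigma=f'^\sigma$ for all $\sigma\in\Sigma$ are equal.
\end{proposition}
\begin{proof}
Suppose $f\neq f'$. The tuples $f^J,f'^J$ realize the datum obtained by keeping the spherical roots supported in $J$ and the colors moved by $J$. So, by induction on $|S|$, every exponent of $f'-f$ has support $S$. None of these exponents is proportional to a spherical root, so $|\Sigma|\geq2$. It follows that no simple root $\alpha$ moves all colors. Otherwise there would be only one color, or we would have $S\smallsetminus S^p=\{\alpha\}$, and either gives $|\Sigma|\leq1$.

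\emph{Step 1: the first difference is tangent.} Let $\lambda$ be a general strictly dominant cocharacter, and replace $f,f'$ by their translates under $\lambda(\varepsilon)$, over the perfect closure of $k(\!(\varepsilon)\!)$. Then $f,f'\equiv v$ modulo the maximal ideal, and $f'-f=\varepsilon^d\delta+\cdots$, where $\delta$ has a single exponent $\gamma$.

Let $\alpha\in S$ and $s\in k$. The two tuples agree on $L_\alpha$, so \eqref{e:E} gives
\[
u_{-\alpha}(s)*f=n*(t*f),\qquad u_{-\alpha}(s)*f'=nm*(t*f'),
\]
with the same $t$. Here $n,m\in P^u$ are $\equiv1$, and so are the values of $t$ on the exponents. Subtracting,
\[
(m-1)(t*f')=\varepsilon^d(u_{-\alpha}(s)-1)\delta+\cdots .
\]
The image of $m$ in $L_J$ is trivial for every proper subset $J\ni\alpha$. So $x_\rho(m)\neq0$ only if $\supp\rho\supseteq S\smallsetminus\{\alpha\}$. For these $\rho$ the vectors $e_\rho v$ are non-zero by \eqref{e:nonzero}, hence independent. Therefore the leading term on the left is a combination of them. Finally, if $\gamma$ is a root then $z_\gamma(\delta)=0$, so $\delta\notin ke_\gamma v$. Thus $\delta$ is tangent.

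Let $\alpha,\alpha'$ be as in Lemma~\ref{l:tangent}(2). Then $S$ is connected, $\alpha$ is an end of $S$, and every color is moved by $\alpha$ or by $\alpha'$.

\emph{Step 2: $S\smallsetminus S^p=\{\alpha,\alpha'\}$.} Suppose that a third simple root $\eta$ lies in $\Sigma$. It shares one color with $\alpha'$, and the other with $\alpha$ but not with $\alpha'$. So all colors are in $\A$ and $S\smallsetminus S^p\subseteq\Sigma$. Since $\Sigma\perp S^p$, we get $S^p=\varnothing$, and we may take $\eta$ adjacent to $\alpha$ or $\alpha'$. By Lemma~\ref{l:share}, $\eta$ and $\alpha$ have the same coefficient in their common color. This contradicts Lemma~\ref{l:tangent}(2).

So a third root $\eta\notin S^p$ would be the partner of $\alpha$ or of $\alpha'$. A root with a partner has no neighbor in $S^p$. If both $\alpha$ and $\alpha'$ had partners, $S$ would consist of four roots and would be disconnected, by Lemma~\ref{l:partner}(2). So only one has a partner, and the other is adjacent both to it and to $\eta$. As $\alpha$ is an end, the split root is $\alpha+p^\ell\eta$, and $\ell>0$ by Lemma~\ref{l:tangent}(2). Some non-split $\tau\in\Sigma$ has $\alpha'$ in its support. By Table~\ref{tab} this support misses $\alpha$ or $\eta$, and the missing root is then not orthogonal to $\tau$. This contradicts Lemma~\ref{l:partner}(1).

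\emph{Step 3: the case $|S|\geq3$.} We have $\gamma\perp S^p$ and $\pr\alpha\gamma=2+\pr\alpha{\gamma-\alpha}\geq0$, so $\gamma$ is a dominant root. The properties of $\alpha$ leave three cases:
\begin{itemize}
\item $\gamma=\alpha_1+\dots+\alpha_n$ in $\mathsf A_n$ or in $\mathsf B_n$, with $\{\alpha,\alpha'\}=\{\alpha_1,\alpha_n\}$;
\item $\gamma$ is the highest short root of $\mathsf C_n$, with $\{\alpha,\alpha'\}=\{\alpha_1,\alpha_2\}$.
\end{itemize}
For these sets $S^p$, Table~\ref{tab} allows at most one ray other than that of $\gamma$, namely $\alpha_2+2\alpha_3+3\alpha_4$ in $\mathsf B_4$ and $\alpha_1$ in $\mathsf C_n$. Since $|\Sigma|\geq2$ we get $\gamma\in\Sigma$, a contradiction.

\emph{Step 4: the case $|S|=2$.} Here $\gamma=\alpha+\alpha'\in\Xi$ and $n_{\alpha'\alpha}=1$, and $\Sigma$ consists of multiples of $\alpha$ and $\alpha'$. By primitivity, if one of them is doubled then so is the other, contrary to ($\Sigma1$). So $\Sigma=S$. Choose a color $D$ with $c(D,\gamma)>0$, taking the shared color if there is one. Let $E,E'\neq D$ be moved by $\alpha,\alpha'$ respectively. Their weights are $\omega_\alpha$ and $\omega_{\alpha'}$.

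Let $\partial,\partial'$ denote $e_{-\alpha},e_{-\alpha'}$ acting by left translation, and let $n=n_{\alpha\alpha'}$. Applying $e_\alpha$ and $e_{\alpha'}$ on the left shows that
\[
Q(F,F')=n(\partial'\partial F)F'+F(\partial\partial'F')-n(\partial F)(\partial'F')
\]
is a $G$-equivariant map $V(\omega_\alpha)\otimes V(\omega_{\alpha'})\to V(\omega_\alpha+\omega_{\alpha'}-\gamma)$. So $Q(f_E,f_{E'})/f_Ef_{E'}$ is a multiple of $\varphi_{-\gamma}$. It has no pole along $D$, hence it is zero. The same holds for $f'$, and the components with exponent $\gamma$ give
\[
Q(\delta_E,v_{E'})+Q(v_E,\delta_{E'})=0 .
\]
Since $Q(v_E,v_{E'})=0$, this relation also holds for $e_\gamma v$. So we may assume that $\delta_E=0$ and that $e_{-\alpha}\delta_{E'}$ is a non-zero multiple of $e_{\alpha'}v_{E'}$. But then $Q(v_E,\delta_{E'})(1)=(e_{-\alpha'}e_{-\alpha}\delta_{E'})(1)\neq0$, a contradiction.
\end{proof}

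Since $\Sigma$ is linearly independent, Lemma~\ref{l:rk1} and Proposition~\ref{p:uniq} show that all realizations of $\s$ are $T$-conjugate. With Propositions~\ref{p:sol}(1) and~\ref{p:axioms}, this proves uniqueness in Theorem~\ref{thm:groups} under our standing assumption.

\section{Existence}\label{s:exist}

\subsection{Untwisted data}

\begin{proposition}\label{p:red}
Every untwisted datum with $\Xi=\Lambda\Sigma$ has a realization with exponents in $\N\Sigma$.
\end{proposition}
\begin{proof}
The triple $(S^p,\Sigma,\A)$ is a spherical system in Luna's sense. By the main theorem of \cite{BP}, it is the system of a wonderful variety over $K=\overline{\Q}_p\cong\mathbb C$. Proposition~\ref{p:sol} holds over $K$, with $\Z$ in place of $\Lambda$ and with the same $z_\beta$. It gives a solution $f$ whose exponents lie in $\N\Sigma$ and span $\Q_{\geq0}\Sigma$.

Let $\mathrm{val}(f_\mu)$ be the valuation with respect to the integral form of $K[G]$, and consider the polyhedron of real cocharacters
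\[
\Pi=\{\lambda\mid\langle\lambda,\mu\rangle+\mathrm{val}(f_\mu)\geq0\text{ for all exponents }\mu\}.
\]
If $t\in T(K)$ has valuation $\lambda\in\Pi$, then $t*f$ is integral. Its reduction $f_\lambda$ is a solution in characteristic $p$, because $\nf$ is defined over $\Z_{(p)}$. The exponents of $f_\lambda$ are those $\mu$ whose inequality is an equality at $\lambda$. Take $\lambda$ in the interior of a face of codimension $2$. Then Proposition~\ref{p:sol}(2) and (K5) show that the inner normals of adjacent facets of $\Pi$ are non-acute.

As in \cite{Co34}, the same then holds for any two facets. Indeed, a facet is cut out in its hyperplane by the adjacent ones, so the orthogonal projection onto that hyperplane maps $\Pi$ into $\Pi$. It suffices to apply this to an interior point of another facet.

The normals lie in $\Q_{\geq0}S$ and are pairwise non-acute, so they are linearly independent. Hence some rational $\lambda$ lies on all facets. For this $\lambda$, the exponents of $f_\lambda$ span the dual of the recession cone of $\Pi$, which is $\Q_{\geq0}\Sigma$.
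\end{proof}

\subsection{Folding}\label{s:fold}
Let $\mathrm{Fr}$ be the Frobenius endomorphism of the split form of $G$. For $g\in G(k)$ put $\iota(g)=(\mathrm{Fr}^ig)_{i\in\Z}$.

\begin{lemma}\label{l:inj}
If all coefficients of $\omega$ are $<p$, then $\Lie U^-$ kills only the line $kv_\omega$ in $V(\omega)$. For any $\omega'$, the product map $V(\omega)\otimes V(\omega')^p\to V(\omega+p\omega')$ is then injective.
\end{lemma}
\begin{proof}
If $\Lie U^-$ kills $F$, then $F/v_\omega$ is a $p$-th power on the flag variety with poles of order $<p$, so it is constant. The kernel of the product map is stable under $\Lie U^-$, and does not meet its space of invariants $v_\omega\otimes V(\omega')^p$. So the kernel is zero.
\end{proof}

\begin{proposition}
Every $p$-spherical datum has a realization over $\mathbb F_p$.
\end{proposition}
\begin{proof}
Copy the choices defining the $z_\beta$ to each factor of $G^\Z$. By Proposition~\ref{p:red}, each $\s_I$ has a realization. By Lemma~\ref{l:rk1}, the torus orbit of its truncation to $\sigma[i]$, restricted to $\supp\sigma[i]$, is Frobenius-stable and does not depend on $I$ or $i$. Choose an $\mathbb F_p$-point of this orbit for each $\sigma$, by Lang's theorem.

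By Proposition~\ref{p:uniq}, $\s_I$ has exactly one realization with these truncations. So these realizations are defined over $\mathbb F_p$, and they are compatible with shifts and with restriction to smaller windows. We obtain functions $\tilde f_{D[i]}$, each involving finitely many factors of $G^\Z$.

Put $f_D=\tilde f_{D[0]}\circ\iota$. Then $f$ is a tuple, and $\tilde f_{D[i]}\circ\iota=f_D^{p^i}$. By \eqref{e:digits}, and because derivations kill $p$-th powers, we have
\begin{equation}\label{e:pull}
\varphi_\mu\circ\iota=\varphi_{\iota^*\mu},\qquad z_{\beta[i]}(\iota(g)*\tilde f)=z_\beta(g*f)^{p^i}.
\end{equation}
In particular $f$ is normal. By Lemma~\ref{l:inj}, the exponents of $f_D$ are exactly the images under $\iota^*$ of those of $\tilde f_{D[0]}$. So the exponents of $f$ span $\Q_{\geq0}\Sigma$.

Each component of \eqref{e:E} for $\tilde f$ involves finitely many factors and colors, so it holds at $\iota(g)$ for $g\in\Omega$. The unipotent element that normalizes $\iota(g)*\tilde f$ is given by shift-invariant formulas over $\mathbb F_p$. It therefore equals $\iota(u)$ for some $u\in P^u$. Composing with $\iota$ gives $g*f=u*\sum\varphi_{-\mu}(g)f_\mu$, which is \eqref{e:E}.
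\end{proof}

With Proposition~\ref{p:real}, this proves Theorem~\ref{thm:groups} under our standing assumption.

\section{Non-reduced stabilizers}\label{s:nonred}

In this section $p\geq5$. Given $\s$ and $e$, let $q_\beta$ be the minimum of $p^{e_D+\ell(D,\alpha)}$ over $\alpha\in\supp\beta$ and $D$ moved by $\alpha$, with $q_\beta=\infty$ if $\supp\beta\subseteq S^p$. Define $z_\beta$ using a pair that attains the minimum. Then $z_{\beta[i]}$ uses an upper color whenever $\supp\beta[i]$ moves one, that is, whenever $p^i\geq q_\beta$. Take $f,\tilde f$ as in \S\ref{s:fold}, and put
\[
F_D=f_D^{p^{e_D}},\qquad y_\beta(g)=z_\beta(g*f)^{q_\beta}.
\]
Each $y_\beta$ is a linear combination of coordinates of the vectors $gF_D/F_D(g)$.

\subsection{The open cell}\label{s:cell}

\begin{proposition}\label{p:cell}
Let $\HH$ have reduced part $H(f)$ and invariants $(e,M)$. Then \textup{(M1)} holds, and $k[\Omega/\HH]$ is the polynomial ring in the $y_\beta$ over $k[\varphi_\chi\mid\chi\in M]$. In particular $\HH$ is determined by its invariants.
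\end{proposition}
\begin{proof}
By the definition of $e$, condition (M1) holds and $\HH$ fixes the lines $kF_D$. So the $y_\beta$ are $\HH$-invariant, and $\pr\alpha M\subseteq q_\alpha\Z$ (read as $0$ if $q_\alpha=\infty$). The image of $B\cap\HH$ in $T$ is the scheme-theoretic kernel $T_M$ of $M$. The variety $\Omega/\HH$ is a homogeneous bundle over $T/T_M$ with fiber $U/\Gamma$, where $\Gamma=U\cap\HH$. It is therefore enough to show that the $y_\beta$ generate $k[U]^\Gamma$.

We claim that no non-zero sum $\sum a_{\alpha,r}x_\alpha^r$, over $\alpha\in S$ and powers $r<q_\alpha$ of $p$, vanishes on $\Gamma$. The weights $r\alpha$ are distinct modulo $M$. Indeed, if $r\alpha-r'\alpha'\in M$ with $r\leq r'$, then $pr$ divides $2r+r'n_{\alpha\alpha'}$, so $r=r'$. If $\alpha\neq\alpha'$, then by symmetry $p$ divides both $2+n_{\alpha\alpha'}$ and $2+n_{\alpha'\alpha}$, one of which is $2$ or $3$. So, using the action of $T_M$, we may suppose that a single $x_\alpha^r$ vanishes on $\Gamma$.

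Then $\alpha\notin S^p$, because $U=P^u\Gamma_{\rm red}$. Since $\mathbb G_a$-torsors over $T/T_M$ are trivial, $\Omega/\HH$ carries a $T$-eigenfunction $Y$ with $Y(ug)=Y(g)+x_\alpha(u)^r$. It has the form $(w_{\alpha,D}+a\varphi_{-\alpha})^r$, where $a=0$ if $\alpha\notin\Xi$. On a general $\alpha$-line it has a pole of order $r$ or $2r$ at some color. But the orders there of functions on $G/\HH$ are divisible by $q_\alpha$. This proves the claim.

Let $U_i$ be generated by the root subgroups of height $\geq i$. Then the image of $\Gamma\cap U_i$ in $U_i/U_{i+1}$ contains the subgroup scheme $\{x_\beta^{q_\beta}=0\}$ of each root subgroup of height $i$. For $i=1$ this is the claim. For larger $i$, write $\beta=\rho+\alpha$ and take commutators: if $x$ and $x'$ are universal points with $x^{q_\rho}=x'^{q_\alpha}=0$, then $(xx')^r\neq0$ for $r<\min(q_\rho,q_\alpha)=q_\beta$.

Now let $\psi\in k[U]^\Gamma$ involve only coordinates of height $\leq i$. By the above, it involves those of height $i$ only through the $x_\beta^{q_\beta}$. Since $y_\beta|_U$ is $x_\beta^{q_\beta}$ plus a polynomial in lower coordinates, $\psi$ is a polynomial in these $y_\beta$. Its coefficients involve only lower coordinates, and they are $\Gamma$-invariant. We conclude by induction on $i$.
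\end{proof}

\subsection{Exceptional pairs}
From now on roots and colors are those of $\widetilde\s$, and we work in sufficiently large windows. Let $f^+$ be the upper part of $\tilde f$. It is a normal tuple for its own parabolic subgroup $P^+$, and we write $\nf^+$ for the corresponding normal form.

Let $\cC$ be the set of $\mu\in\N\widetilde\Sigma$ on which all lower colors are $\leq0$. Call $\mu$ \emph{neutral} if they all vanish on it. By \eqref{e:digits}, condition (M1) has the following consequence.
\begin{itemize}
\item[(P)] If $\iota^*\mu\in M$ and $D\in\Delta$, then the first non-zero term of the sequence $(c(D[i],\mu))_{i<e_D}$, if there is one, is divisible by $p$.
\end{itemize}

\begin{lemma}\label{l:comb}
Let $\theta\neq\theta'$ be mixed roots with the same upper color $E$. Put $n=n_{\theta\theta'}$ and $n'=n_{\theta'\theta}$. Then $\theta'+(1+n)\theta$ and $\theta+(1+n')\theta'$ are exponents of $\tilde f_E$. If $p=(1+n)(1+n')-1$, then all exponents of $\tilde f_E$ supported in $\{\theta,\theta'\}$ lie in the lattice spanned by these two.
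\end{lemma}
\begin{proof}
Let $D,D'$ be the lower colors of $\theta,\theta'$. On the line $u_{-\theta}(s)$ we have $\tilde f_E=1$ and $\tilde f_D=1+as$ with $a\neq0$. So $\varphi_{-\theta'}=(1+as)^{1+n}$ there. On the other hand $w_{\theta',D'}$ has degree $\leq n$ in $s$, because $\theta$ does not move $D'$. By \eqref{e:wr}, $w_{\theta',E}$ has degree $1+n$. This and symmetry give the first assertion.

For the second, restrict to the semisimple group with simple roots $\theta,\theta'$. Consider the subgroup generated by $\ker(\theta-\theta')\subset T$ and $\ker(x_{-\theta}+x_{-\theta'})\subset U^-$. It is spherical, with colors $v_{\omega_\theta}$, $v_{\omega_{\theta'}}$ and $F=(e_\theta+e_{\theta'})v_E$. By uniqueness, $\tilde f_E$ is proportional to a translate of $F$.

We have $(be_\theta+b'e_{\theta'})F=(be_\theta e_{\theta'}+b'e_{\theta'}e_\theta)v_E$. This vector vanishes as soon as $e_{-\theta}$ and $e_{-\theta'}$ kill it. That is a linear system in $b,b'$ with determinant $(1+n)(1+n')-1=0$. So the stabilizer of the line $k\tilde f_E$ in the Lie algebra has dimension $>\dim U$, and it contains some $h\neq0$ in $\Lie B$. Applying the $z_\beta$ shows that $h\in\Lie T$. All exponents vanish on $h$, so they lie in a proper sublattice of $\Z\theta+\Z\theta'$. The two exponents already found span a sublattice of index $p$.
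\end{proof}

\begin{lemma}\label{l:exc}
Assume \textup{(M1)} and \textup{(M2)}. An exceptional pair $\theta,\theta'$ is a double edge with $p=5$, or a triple edge with $p=7$. Its lower colors $D,D'$ are moved by no other root, and all other lower colors vanish on $\theta$ and $\theta'$.
\end{lemma}
\begin{proof}
On $\theta+(1+n')\theta'$ the color $D$ takes the value $1-(1+n)(1+n')\in\{-3,-5,-7\}$, and its shifts vanish. So (P) gives the first assertion. The second follows from Lemma~\ref{l:share}.

Let $\theta$ be the long root, and $\mu=2\theta+\theta'$. If the third assertion fails, (P) gives a lower color $E\neq D,D'$ such that $c(E,\mu)$ is a non-zero multiple of $p$. Let $\eta$ move $E$. If $\eta$ also moves the upper color of the pair, then $\eta$ is mixed. By the first assertion it is orthogonal to $\theta$ and $\theta'$, so $c(E,\mu)=-3$. Otherwise $0\geq c(E,\mu)\geq\pr\eta\mu\geq-2$. Both cases are impossible.
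\end{proof}

\subsection{Admissibility is necessary}
Let $\HH$ be as in Proposition~\ref{p:cell}. The coordinates of $gF_D/F_D(g)$ lie in $k[\Omega/\HH]$, and the $y_\beta$ vanish on $T$. So the exponents of $F_D$ lie in $M$. By Lemma~\ref{l:inj},
\begin{equation}\label{e:inM}
\iota^*\mu\in M\quad\text{for every exponent $\mu$ of $f^+$.}
\end{equation}
Lemma~\ref{l:comb} now gives (M2). We turn to (M3).

\begin{lemma}\label{l:teeth}
The upper color of a mixed root $\eta$ is moved by at most one other root $\theta$, and $\theta$ is mixed. If $\theta\perp\eta$, then $\theta+\eta$ is a neutral exponent of $f^+$.
\end{lemma}
\begin{proof}
A root $\theta$ with two upper colors is an exponent of $f^+$, and all colors are $\geq-4$ on it. By (P) it is neutral. So it cannot share a color with $\eta$, whose lower color would be negative on it.

If two roots moving the upper color are adjacent, Lemma~\ref{l:exc} excludes a third one. Otherwise $\theta+\eta$ is an exponent by Lemma~\ref{l:comb}. The lower color of a third root would take the value $-2$ on it, and the other lower colors take values in $[-3,0]$. Now apply (P).
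\end{proof}

For a finite set $\Theta\subset\widetilde\Sigma$, let $f^{+\Theta}$ be the upper part of $\tilde f^\Theta$.

\begin{lemma}\label{l:min}
If $\cC\cap\N\Theta\neq0$, then $f^{+\Theta}\neq v$. Conversely, suppose $f^{+\Theta}\neq v$, and let $\gamma$ be its smallest exponent for a general strictly dominant cocharacter, with component $\delta$. Then $\gamma\in\cC$, and $\gamma$ is a simple root $\alpha$ or a sum $\alpha+\rho$ with $\rho$ a positive root. If $|\supp\gamma|\geq2$, then $\delta$ is tangent for $L_{\supp\gamma}$, and we can choose $\alpha$ with $0\neq e_{-\alpha}\delta\in ke_\rho v$.
\end{lemma}
\begin{proof}
If $f^{+\Theta}=v$, then $H(\tilde f^\Theta)$ lies in the parabolic subgroup opposite to $P^+$. Lemma~\ref{l:complete} then gives the first assertion.

By \eqref{e:E} and the minimality of $\gamma$, the $\gamma$-component of $\nf^+(g*f^{+\Theta})$ is $\varphi_{-\gamma}(g)\delta$. So $\varphi_{-\gamma}$ is regular wherever no upper member of $\tilde f^\Theta$ vanishes. Suppose that a lower color $D$ has $c(D,\gamma)>0$. Let $\eta$ move $D$, with $\eta\in\Theta$ if $D$ is one of two colors of a root. Then $\varphi_{-\gamma}$ has a pole in this open set on a general $\eta$-line, which is absurd. Hence $\gamma\in\cC$.

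If $\supp\gamma=\{\alpha\}$, then $\gamma$ is $\alpha$ or $2\alpha$. Otherwise we expand $u_{-\alpha}(s)*f^{+\Theta}=n*(t*f^{+\Theta})$ as in Step~1 of Proposition~\ref{p:uniq}, and obtain $(n-1)v=\varepsilon^d(u_{-\alpha}(s)-1)\delta+\cdots$. Here $nv\in(P^+)^uv$, so $\delta$ is tangent by \eqref{e:nonzero} and normality. Some $e_{-\alpha}\delta$ is non-zero by Lemma~\ref{l:inj}.
\end{proof}

\begin{lemma}\label{l:neutral}
Let $\Theta$ contain no member of an exceptional pair, and be minimal with $\cC\cap\N\Theta\neq0$. Then $f^+$ has a neutral exponent in $\N\Theta$ which is a sum of at most two roots, one of them simple.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:teeth} we may assume that the mixed roots in $\Theta$ have distinct upper colors. Let $\lambda$ be a dominant cocharacter which vanishes on these simple roots and on no others. Take $\gamma,\delta,\alpha,\rho$ as in Lemma~\ref{l:min}, for a small perturbation of $\lambda$. By minimality, $\gamma$ involves all of $\Theta$.

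Suppose that $\gamma$ is not neutral. By (P), some lower color $D$ has $c(D,\gamma)$ a negative multiple of $p$. Let $\eta$ move $D$. If $\gamma$ is twice a simple root, its pairings with colors have no prime factor $\geq5$, so this case does not arise. In all other cases $\pr\eta\gamma\geq-4$. Hence $\eta$ moves a second color $E$, with $c(E,\gamma)>0$. Thus $E$ is upper, $\eta$ is mixed, and $E$ is moved by a mixed root $\theta\in\Theta$. We have $\theta=\eta$ or $\theta\perp\eta$.

By Lemma~\ref{l:tangent}(1), either $\gamma$ is a root, or $\alpha$ moves all upper colors moved by $\supp\gamma$, including $E$. In both cases $\pr\eta\gamma\geq-3$, so
\[
c(E,\gamma)\geq2 .
\]
If all roots in $\Theta$ were mixed, Lemma~\ref{l:tangent}(2) would show that $\gamma$ is a sum of two distinct elements of $\Theta$, and then $c(E,\gamma)\leq1$. So they are not all mixed. By Lemma~\ref{l:min} and the minimality of $\Theta$, $\lambda$ is then positive on all exponents of $f^{+\Theta}$. Let $\xi$ be the sum of the components on which $\lambda$ is smallest.

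Let $D_\theta$ be the lower color of $\theta$, and $b=-c(D_\theta,\gamma)\geq0$. We claim that $b=0$. Expand \eqref{e:E} for $\lambda(\varepsilon)*\tilde f^\Theta$ at $u_{-\theta}(s)$, as before. Again $n\equiv1$: at $\varepsilon=0$ the upper part is $v$ and all exponents are supported on mixed roots, so all $z_\beta$ vanish. This time $t$ is not $\equiv1$, and we obtain, with $a\neq0$,
\[
u_{-\theta}(s)\xi-\textstyle\sum_\mu(1+as)^{-c(D_\theta,\mu)}\xi_\mu\in\sum_\beta ke_\beta v .
\]
Compare coefficients of powers of $s$. The vector $\xi'=\xi_{\gamma+b\theta}$ is non-zero, and $e_{-\theta}^{(j)}\xi'\in\sum ke_\beta v$ for $j>b$. By \eqref{e:inM} we have $\iota^*(b\theta)\in M$, so $p$ divides $b$ by (P).

Suppose $b\geq5$, and put $N=\pr\theta\gamma+2b-1=c(E,\gamma)+b-1>b$. A non-zero component of $\xi'$ has $\theta$-weight $\geq N$, so $e^{(j)}_{-\theta}\xi'\neq0$ for some $j\geq N$. Then $\gamma+(b-j)\theta$ is a root whose pairing with $\theta^\vee$ is $\leq1-N\leq-5$. This is absurd, so $b=0$.

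Consequently $c(D,\gamma)=\pr\eta\gamma-\pr\theta\gamma$, and $\theta\neq\eta$. If $\gamma$ is a root, this number is $\geq-4$, a contradiction. Otherwise $E$ is the only upper color moved by $\supp\gamma$. Since $\theta+\eta$ is neutral, every neighbor of $\theta$ or $\eta$ moves an upper color other than $E$, and so lies outside $\supp\gamma$. As $e_\rho v\neq0$, we get $\alpha,\rho\in\{\theta,\eta\}$. But $\eta\notin\Theta$, so $\gamma=2\theta$, which is not in $\cC$.
\end{proof}

Now let $\mu\neq0$ be as in (M3). Subtracting a rational multiple of an exponent given by Lemma~\ref{l:neutral} reduces the set of spherical roots that $\mu$ involves. By induction, $\mu$ is neutral.

In a window, consider the lower colors not attached to an exceptional pair. By Lemma~\ref{l:exc} and what we have just shown,
\begin{equation}\label{e:dist}
\text{if these colors are $\leq0$ on some $\mu\in\N\Sigma_I$, then they vanish on $\mu$.}
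\end{equation}
By Farkas' lemma they form a distinguished set: some combination of them with positive coefficients is $\geq0$ on $\Sigma_I$. By \cite[Theorem~3.1]{Br13}, the submonoid of $\N\Sigma_I$ on which a distinguished set vanishes is free. A basis element $\tau$ is either a member of an exceptional pair, or spans the ray $\cC\cap\N\Theta$ for some $\Theta$ as in Lemma~\ref{l:neutral}. In the second case, the exponent provided by that lemma is $j\tau$ with $j\leq3$, because every positive root has a coefficient $1$ or $2$. As $\Xi/M$ is $p$-torsion, \eqref{e:inM} gives $\iota^*\tau\in M$. This proves (M3).

\subsection{Admissibility is sufficient}
Let $(\s,e,M)$ be admissible. Enlarge $f^+$ to $f^{++}$ by adding the lower colors of the exceptional pairs. This changes neither $P^+$ nor the $z_\beta$. Property \eqref{e:dist} holds by (M3) and Lemma~\ref{l:exc}.

As functions of $g$, the coordinates of $g*f^{++}$ generate a $P^+$-stable algebra. Its subalgebra $R$ of $(P^+)^u$-invariants is generated by the coordinates of $\nf^+(g*f^{++})$. A $B$-eigenvector of $R$ is a multiple of some $\varphi_{-\mu}$ with $\mu\in\N\Sigma_I$, and it has no pole along the remaining lower colors. By \eqref{e:dist} these colors vanish on $\mu$, so $\mu$ is orthogonal to the Levi subgroup of $P^+$. Hence the derived group of that Levi subgroup acts trivially on $R$. It follows that
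\begin{equation}\label{e:Eplus}
\nf^+(g*f^+)=\textstyle\sum_\mu\varphi_{-\mu}(g)f^+_\mu ,
\end{equation}
and that each exponent is the sum of an element $\mu^0$ as in (M3) and of members of exceptional pairs.

We check that \eqref{e:inM} holds. Let $\theta,\theta'$ be an exceptional pair with upper color $E$. No third root moves $E$: Lemma~\ref{l:exc} excludes a mixed one, and (M3) excludes one with two upper colors. Let $\tau$ be a spherical root occurring in some $\mu^0$. The two lower colors of the pair vanish on $\tau$, so $\pr\theta\tau=\pr{\theta'}\tau$. By Table~\ref{tab}, (S) and ($\Sigma2$), this is possible only if $\supp\tau$ is orthogonal to $\theta$ and $\theta'$.

So all exponents are supported on a Levi subgroup in which each exceptional pair is a direct factor. Therefore the exponents of $\tilde f_E$ are supported in $\{\theta,\theta'\}$, and those of the upper colors not attached to any exceptional pair are of the form $\mu^0$. Now \eqref{e:inM} follows from Lemma~\ref{l:comb}, (M2) and (M3).

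By \eqref{e:Eplus}, the coordinates of $g*f^+$ are polynomials in these $\varphi_{-\mu}$ and in the $z_{\beta[i]}(g*\tilde f)$ with $p^i\geq q_\beta$. Return to $G$ by \eqref{e:pull}. We find that the coordinates of the $gF_D/F_D(g)$ lie in the field
\[
\mathscr K=k(y_\beta,\ \varphi_\chi\mid\chi\in M).
\]
By (M1), each $\varphi_\chi$ with $\chi\in M$ is a character times a Laurent monomial in the $F_D$. Let $\HH$ be the scheme-theoretic stabilizer of the lines $kF_D$ and of these functions. Then $\HH_{\rm red}=H(f)$. The space $G/\HH$ is an orbit in a torus bundle over a product of projective spaces, and the coordinate functions show that $k(G/\HH)=\mathscr K$. In particular its weight lattice is $M$.

Let $e'$ be the multiplicity invariant of $\HH$; clearly $e'_D\leq e_D$. Let $\alpha$ move $D$, and put $r=p^{e'_D+\ell(D,\alpha)}$. Then $w_{\alpha,D}^r$ is a $P_\alpha^u$-invariant element of $\mathscr K$, so it lies in $k(y_\alpha,\varphi_\chi\mid\chi\in M)$. Hence $r\geq q_\alpha$, which gives $e'_D=e_D$ if $D=D(\alpha)$. If $D\neq D(\alpha)$, then \eqref{e:wr} shows that $r\alpha\in M$. Since $c(D,r\alpha)=p^{e'_D}$, condition (M1) again gives $e'_D=e_D$.

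\subsection{Wonderful completions}
A wonderful variety with $r$ boundary divisors has rank $r$. By local factoriality, the valuations of the $B$-stable prime divisors containing the closed orbit are linearly independent on $M$. So no color contains that orbit. The variety is thus the simple toroidal embedding attached to the whole valuation cone \cite{Kn91}, and it is determined by its open orbit.

This embedding exists exactly when $\Sigma$ spans $M\otimes\Q$. It is covered by the translates of an affine chart, whose ring consists of the elements of $k[\Omega/\HH]$ on which all the valuations $\nu_\lambda$ of Proposition~\ref{p:sol} are $\geq0$. The leading terms of $y_\beta$ and $\varphi_\chi$ for $\nu_\lambda$ are the corresponding functions of a truncated solution, and the monomials in these remain linearly independent. So, by Proposition~\ref{p:cell}, the ring of the chart is
\[
k[y_\beta]\otimes k[\varphi_{-\mu}\mid\mu\in M\cap\Q_{\geq0}\Sigma].
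\]
It is regular if and only if $M$ has a basis on the rays of $\Sigma$. In that case the boundary divisors are coordinate hyperplanes, and the embedding is wonderful. Theorem~\ref{thm:schemes} is proved.

\section{Type $\mathsf G_2$ in characteristic $3$}\label{s:G2}

Let $p=3$. In a factor $\mathsf G_2$, let $\alpha$ be the short and $\beta$ the long simple root. The special isogeny $\pi$ is bijective on points, and exchanges long and short root subgroups. Statements (K1)--(K5) remain true once the $\pi$-images of the last two rows are added to Table~\ref{tab}. We normalize each $c(D,-)$, $D\in\A$, to have maximum $1$ on $\Sigma$.

\subsection{Data satisfying (G)}
For a root of a factor $\mathsf G_2$ whose support contains $\alpha$, we define $z$ using a color moved by $\alpha$ and not by $\beta$, and a chain starting at $\alpha$. Such chains avoid the structure constant $3$. With this choice, normal forms exist, and Propositions~\ref{p:sol}(2), \ref{p:real} and~\ref{p:red} hold with the same proofs.

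In Lemma~\ref{l:partner}(2), the two instances of ($\Sigma2$) show that the two edges have the same multiplicity. Condition (G) shows that they have the same orientation.

In Proposition~\ref{p:unfold} we must exclude one new case with $m=3$. Here $\sigma=\beta$ shares no color with $\alpha$, while $\alpha$ shares $D$ with a root $\eta$ in another factor. Since $c(D,\beta)\neq0$, the other color of $\eta$ is moved by $\beta$. The two integers \eqref{e:recip} then have product $1$, so $m=1$.

\subsection{The group $\mathsf G_2$}

\begin{lemma}\label{l:G2}
Let $H$ be a spherical subgroup of $G=\mathsf G_2$. The invariants of $H$ or of $\pi(H)$ form a datum satisfying \textup{(G)}. If those of $H$ do, then the weight of each of its colors has a coefficient prime to $3$. Moreover, Proposition~\ref{p:uniq} holds for $G$.
\end{lemma}
\begin{proof}
Multiplying $H$ by its connected normalizer does not change the colors, and makes the rank equal to $|\Sigma|$ \cite[\S6]{Kn91}. In rank $\leq1$ the lemma follows from (K4) and Proposition~\ref{p:red}. In rank $2$ we have $\dim H=6$, and $H^\circ$ has $2+\operatorname{rk}X(H^\circ)$ colors.

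Suppose first that $H^\circ$ contains a maximal torus, so that it is given by a set of four roots. If it is reductive, it has type $\mathsf A_1\times\mathsf A_1$. If it is neither reductive nor solvable, its roots are $\pm\beta$, $3\alpha+\beta$, $3\alpha+2\beta$, up to conjugacy and $\pi$. If it is solvable, then up to conjugacy and $\pi$ it lacks the positive roots $\{\alpha,\beta\}$ or $\{\alpha,\alpha+\beta\}$. These four groups are self-normalizing. The first and the third are $\pi$-stable up to conjugacy.

Suppose next that $H^\circ$ contains no maximal torus. If it is not solvable, it has no characters. Up to $\pi$, it lies in a parabolic subgroup with Levi factor $L_\beta$. It has only two colors, so Lemma~\ref{l:complete} shows that $\beta^\vee$ is positive on both spherical roots. This gives $\Sigma=\{2\beta,\alpha+\beta\}$, contrary to (K5).

So $H^\circ$ is solvable. It is then the product of a one-dimensional torus and the kernel in $U^-$ of some $x_{-\alpha}^q+x_{-\beta}^{q'}$, with $\min(q,q')=1$. This group is self-normalizing. Its colors have weights $\omega_\alpha$, $\omega_\beta$ and $q\omega_\alpha+q'\omega_\beta$, and its invariants form a datum which determines $q$ and $q'$.

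Proposition~\ref{p:red} realizes four data without shared colors: $\Sigma=\{2\alpha,2\beta\}$, $\Sigma=\{\alpha,\alpha+\beta\}$, and $\Sigma=S$ with the colors of $\alpha$ taking the values $(0,-3)$ or $(-1,-2)$ on $\beta$. They are distinct even up to $\pi$, so they give the four groups above. The $\pi$-images of the second and fourth violate (S) and (A3) respectively. This proves the first two assertions, and shows that the invariants separate conjugacy classes.

In rank $2$, two realizations of a datum therefore satisfy $f'=t*f$. Suppose that their truncations agree. By (K4), the exponents of $f^\sigma$ span $\Lambda\sigma$ for $\sigma=\alpha+\beta$, and this is clear for the other $\sigma$ that occur. So $t$ is trivial on $\Xi=\Lambda\Sigma$, and $f'=f$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:groups}}
Let $H\subset G$ be spherical, and let $L$ be a factor $\mathsf G_2$. The $f_D|_L$ are products of equations of colors of the localization of $G/H$ at $L$, whose spherical roots are those supported in $L$ \cite[\S4]{Kn14a}. By Lemma~\ref{l:G2} we may apply $\pi$ to some factors so that (S), (A3) and the first part of (G) hold within each of them. Two factors violating the second part of (G) support no spherical root of their own, by ($\Sigma2$), and we apply $\pi$ to one of them.

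Once these conditions hold, Lemma~\ref{l:G2} and (K1) show that the $f_D$ are powers as required on the cosets of each factor $\mathsf G_2$. So Lemma~\ref{l:tuple} holds, and with it Propositions~\ref{p:sol}(1) and~\ref{p:axioms}.

It remains to prove Proposition~\ref{p:uniq} when $S$ properly contains a component $\mathsf G_2$. Then $S$ is disconnected, and Step~1 together with Lemma~\ref{l:tangent}(1) already gives a contradiction. These arguments use \eqref{e:nonzero} for a root of $\mathsf G_2$ only if $S=\{\alpha,\beta,\eta\}$. In that case it suffices to have a color moved by $\alpha$ alone.

If $\alpha\in\Sigma$, such a color exists by Lemma~\ref{l:share}. Otherwise it exists unless $\alpha\in S^p$ or $\alpha$ is the partner of $\eta$. In these two cases no spherical root involves $\beta$, by (G) and ($\Sigma2$), so no exponent has support $S$.

Thus Proposition~\ref{p:uniq} holds for all data satisfying (G), and \S\ref{s:fold} applies without change. \qed

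\end{document}
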